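\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
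\newcommand{\sF}{\mathscr{F}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\id}{id}

\title{Lipschitz decompositions of arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the least surface area needed to cut an arbitrary open set $\Omega\subsetneq\R^{d+1}$ into disjoint Lipschitz graph domains. It is the measure of the part of $\partial\Omega$ at which $\Omega$ has positive upper density, plus a sum over the Whitney cubes on which the distance to the boundary is far from affine. A single decomposition achieves this in all boundary balls at once, and its pieces have Lipschitz constant $10$ in every dimension. If $\Omega$ is linearly locally acyclic, the total area is at most a constant times $\Hd(\partial\Omega)$. For planar domains this hypothesis is simple connectivity, so this extends a theorem of Peter Jones to all dimensions. We also obtain disjoint decompositions for Reifenberg flat and uniformly rectifiable boundaries, and the sharp estimate for lower content regular sets, answering questions of Krandel.
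\end{abstract}

\noindent\textbf{Mathematics Subject Classification:} 28A75, 28A78, 49Q15

\tableofcontents

\section{Introduction}

\subsection{Overview}
One way to prove an estimate on a rough domain is to cut the domain into pieces where the estimate is known and then add up. This requires pieces of uniformly good shape and cuts of controlled area. Throughout, $d\ge1$, $n=d+1$, and $\Omega$ is a nonempty open proper subset of $\R^n$.

\begin{definition}[Lipschitz graph domains, covers and decompositions]
An \emph{$M$-Lipschitz graph domain} is the image under a similarity of a set $\{t\omega:\omega\in\mathbb S^d,\ 0\le t<r(\omega)\}$, where $r:\mathbb S^d\to[\frac1{1+M},1]$ is $M$-Lipschitz. An \emph{$M$-Lipschitz cover} of $\Omega$ is a countable family of such domains, contained in $\Omega$, that covers Lebesgue almost all of $\Omega$. It is an \emph{$M$-Lipschitz decomposition} if the domains are pairwise disjoint and their closures cover $\Hd$-almost all of $\Omega$.
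\end{definition}

The model result is the following step in Jones's proof of the Analyst's Traveling Salesman Theorem.

\begin{theorem}[\cite{Jon90}, Theorem 2]\label{t:jones}
There is an absolute constant $M$ such that every simply connected $\Omega\subsetneq\R^2$ with $\mathcal H^1(\partial\Omega)<\infty$ has an $M$-Lipschitz decomposition $\{\Omega_j\}$ with $\sum_j\mathcal H^1(\partial\Omega_j)\le M\mathcal H^1(\partial\Omega)$.
\end{theorem}

Bishop \cite{Bis12} gave a second proof, and Friedrich \cite{Fri18} proved a related planar result for John domains. The closest work in higher dimensions is that of Krandel \cite{Kra}, who proved three theorems about $\Omega\cap B(0,1)$. If $\partial\Omega$ is Reifenberg flat and a square sum of beta numbers is uniformly bounded, he constructs a decomposition whose Lipschitz constant depends on that bound. If $\partial\Omega$ is only Reifenberg flat, or is uniformly rectifiable, he constructs a cover of bounded overlap. He conjectures that the beta hypothesis can be removed, asks whether the covers can be made disjoint, and asks whether there is a version for lower content regular sets \cite[Sections 1 and 7]{Kra}. Mourgoglou and Tolsa \cite{MT24} construct disjoint Lipschitz subdomains of corkscrew domains with uniformly rectifiable boundary, leaving a buffer region between them. All of these are sufficient conditions, and we take up the general problem.

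\begin{question}
Let $\cL(\Omega)$ be the infimum of $\sum_j\Hd(\partial\Omega_j)$ over all $10$-Lipschitz decompositions of $\Omega$. What is the size of $\cL(\Omega)$ for an arbitrary open set?
\end{question}

Put $\delta(x)=\dist(x,\Omega^c)$. Let $\sW$ be the family of \emph{Whitney cubes}: the maximal closed dyadic cubes $W$ with $\dist(W,\Omega^c)\ge10\diam W$. We write $x_W$ and $\ell(W)$ for the center and side length of $W$.

\begin{definition}[flat cubes]
Let $\cN_\eps(W)$ be the set of unit vectors $\nu$ for which some affine function $a$ with $\nabla a=\nu$ satisfies $|\delta-a|\le\eps\ell(W)$ on $3W$. We call $W$ \emph{$\eps$-flat} if $\cN_\eps(W)\neq\varnothing$. Let $\partial_+\Omega$ be the set of points of $\partial\Omega$ at which $\Omega$ has positive upper Lebesgue density, and define the measure
\[
\mu_\eps(X)=\Hd(X\cap\partial_+\Omega)+\sum_{\substack{W\in\sW\text{ not $\eps$-flat}\\ x_W\in X}}\ell(W)^d .
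\]
\end{definition}

Flatness in this sense is one-sided: it sees only the part of $\partial\Omega$ nearest to $W$. It is a relative of the weak half-space approximation of \cite{HLMN17}. A \emph{boundary ball} is a ball centered on $\partial\Omega$.

\begin{maintheorem}\label{t:A}
There are $\eps_0(d)>0$ and $A(d)\ge1$ such that the following hold for every $\Omega$.
\begin{enumerate}[label=(\roman*)]
\item There is a $10$-Lipschitz decomposition $\{\Omega_j\}$ of $\Omega$ such that, for every boundary ball $B$,
\[
\sum_j\Hd(\partial\Omega_j\cap B)\lesssim_d\mu_{\eps_0}(AB).
\]
\item If $\{D_i\}$ is any $M$-Lipschitz cover of $\Omega$ and $0<\eps\le\eps_0$, then, for every boundary ball $B$,
\[
\mu_\eps(B)\lesssim_{d,M,\eps}\sum_i\Hd(\partial D_i\cap AB).
\]
\end{enumerate}
In particular, $\cL(\Omega)\simeq_{d,\eps}\mu_\eps(\R^n)$ for every $0<\eps\le\eps_0$.
\end{maintheorem}

No connectivity, corkscrew condition or regularity of $\partial\Omega$ is assumed. The theorem shows that allowing overlaps, or a larger Lipschitz constant, saves at most a constant factor.

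The feature of Theorem \ref{t:jones} that Theorem \ref{t:A} does not yet capture is that topology alone controls the non-flat cubes. We give two conditions under which this happens in every dimension.

\begin{definition}[acyclic and thick sets]
We say that $\Omega$ is \emph{$\lambda$-acyclic} if, for every ball $B\subseteq\R^n$ and every $1\le k\le d$, each integral singular $k$-cycle in $\Omega\cap B$ bounds in $\Omega\cap\lambda B$.

Let $0<\theta\le\frac12$ and let $U$ be open. A ball $B$ is \emph{$\theta$-split} for $U$ if every component of $U\cap B$ has measure at most $(1-\theta)|B|$. We say that $U$ is \emph{$\theta$-thick} if every ball $B(\xi,r)$ with $\xi\notin U$ contains a $\theta$-split ball of radius at least $\theta r$.
\end{definition}

A planar domain is $1$-acyclic exactly when it is simply connected. Thickness is a property of the complement, and holds for example if $|B\setminus\Omega|\ge\theta|B|$ for all balls centered in $\Omega^c$.

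\begin{maintheorem}\label{t:B}
If $\Omega$ is $\lambda$-acyclic or $\theta$-thick, then the decomposition of Theorem \ref{t:A} satisfies
\[
\sum_j\Hd(\partial\Omega_j\cap B)\le C\,\Hd(\partial\Omega\cap AB)
\]
for every boundary ball $B$, where $C$ depends only on $d$ and on $\lambda$ or $\theta$. In particular, $\cL(\Omega)\le C\,\Hd(\partial\Omega)$.
\end{maintheorem}

The case $d=1$ contains Theorem \ref{t:jones}. No degree $k$ can be omitted from the definition of acyclicity, and for $d\geq2$ contractibility is not enough (Section \ref{s:examples}).

Our last theorem answers Krandel's questions. The terminology is recalled in Sections \ref{s:UR} and \ref{s:C}, and $\beta(E)$ is the traveling salesman sum \eqref{e:beta} of Azzam and Schul \cite{AS18}.

\begin{maintheorem}\label{t:C}
Let $\{\Omega_j\}$ be the decomposition of Theorem \ref{t:A}.
\begin{enumerate}[label=(\roman*)]
\item If $\partial\Omega$ is Reifenberg flat with constant small in terms of $d$, then $\sum_j\Hd(\partial\Omega_j\cap B)\lesssim_d\Hd(\partial\Omega\cap AB)$ for every boundary ball $B$.
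\item If $\partial\Omega$ is $\Lambda$-uniformly rectifiable, then $\sum_j\Hd(\partial\Omega_j\cap B(y,r))\lesssim_{d,\Lambda}r^d$ for all $y\in\R^n$ and $r>0$.
\item Let $E$ be a compact $(c,d)$-lower content regular set with $|E|=0$ and $\diam E>0$, and let $\Omega=B(x_0,3\diam E)\setminus E$ with $x_0\in E$. Then $\cL(\Omega)\simeq_{c,d}\beta(E)$.
\end{enumerate}
\end{maintheorem}

In (iii), the bound $\cL(\Omega)\lesssim\Hd(\partial\Omega)$ is false in general (Example \ref{x:cantor}).

\subsection{Outline of the paper and of the proofs}
We use no parameterizations. The central object is a \emph{cut}: a family of Whitney cubes that meets every connected chain of cubes along which $\nabla\delta$ turns. Section \ref{s:prelim} defines cuts and records the results we quote.

Section \ref{s:carve} converts a cut into a decomposition of comparable area. Like Jones and Krandel, we place slanted covers over the cubes where a stopping time ends. The constant $10$ comes from a final Voronoi subdivision. Section \ref{s:covers} goes the other way, and obtains the cubes of a cut from a cover by sets with uniformly rectifiable boundaries. It compares Whitney cubes of a set with those of a subset, as in \cite[Section 2]{Gar22}, and uses the corona decomposition of David and Semmes.

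Section \ref{s:thick} shows that a thick set can be covered by such sets, with total area at most a constant times $\Hd(\partial_+\Omega)$. We minimize the perimeter of the uncovered part plus a small multiple of the area spent, and show that nothing is left uncovered. Variational arguments that produce uniformly rectifiable pieces go back to David and Semmes \cite{DS98}. They were combined with topological hypotheses by David \cite{Dav04} and by Villa \cite{Vil}, who bounds beta sums of topologically stable surfaces. Stopping on the way up from the smallest scale is in the spirit of Azzam and Villa \cite{AV21}.

In Section \ref{s:A} we show that any open set becomes thick after one removes a sphere around each non-flat cube, and we prove Theorem \ref{t:A} by choosing a cut of least weight. Section \ref{s:BC} proves Theorems \ref{t:B} and \ref{t:C}.

\section{Preliminaries}\label{s:prelim}

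\subsection{Conventions and basic definitions}
Balls are open, $r_B$ is the radius of $B$, and $|X|$ is Lebesgue measure. Implicit constants may depend on $d$ and on the parameters fixed in the statement being proved. We use the $5r$ and Besicovitch covering theorems, the isoperimetric and trace inequalities, and Federer's theorem that the perimeter $\Per(X;B)$ is at most the $\Hd$ measure of the essential boundary of $X$ in $B$; see \cite{EG15}.

An $M$-Lipschitz graph domain $D$ is a bi-Lipschitz image of a ball, with distortion depending on $M$ and $d$. So $\partial D$ is uniformly rectifiable, and $|D\cap B(x,r)|\gtrsim r^n$ for $x\in\overline D$ and $r\le\diam D$.

\begin{lemma}\label{l:density}
Suppose that countably many sets $D_i$ cover Lebesgue almost all of $\Omega\cap B$, and $\sum_i(\diam D_i)^d<\infty$. Then $\Hd$-almost every point of $B$ at which $\Omega$ has positive upper density lies in some $\overline{D_i}$.
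\end{lemma}
\begin{proof}
Let $\rho_i=\diam D_i$ and $x_i\in D_i$. Fix $\tau>0$, and let $X$ be the set of $x\in B\setminus\bigcup_i\overline{D_i}$ with $\limsup_{r\to0}r^{-n}|\Omega\cap B(x,r)|>\tau$. Fix $m$ and let $x\in X\setminus\bigcup_{i>m}B(x_i,2\rho_i)$. Choose $B(x,r)\subseteq B$ missing $D_1,\dots,D_m$ with $|\Omega\cap B(x,r)|>\tau r^n$. Every $D_i$ that meets this ball has $\rho_i\le r$, so
\[
\tau r^d\lesssim\sum\{\rho_i^d:i>m,\ x_i\in B(x,3r)\}.
\]
The $5r$ covering theorem gives $\Hd_\infty(X)\lesssim(1+\tau^{-1})\sum_{i>m}\rho_i^d$. Let $m\to\infty$.
\end{proof}

\subsection{Whitney cubes and cuts}
On a Whitney cube $W$ we have $10\diam W\le\delta\le22\diam W$. Cubes that touch have side lengths within a factor $2$, the cubes touching $W$ cover $2W$, and the cubes $5W$ lie in $\Omega$ and have bounded overlap. For $\sS\subseteq\sW$, let $\sS(X)$ be the set of cubes of $\sS$ that meet $X$, and define the \emph{weight}
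\[
w(\sS)=\sum_{W\in\sS}\ell(W)^d.
\]

\begin{lemma}\label{l:flat}
Let $\eps<1$ and $\nu\in\cN_\eps(W)$, with corresponding affine function $a$. Then $\nabla\delta\cdot\nu\ge1-4\eps$ and $|\nabla\delta-\nu|\le\sqrt{8\eps}$ almost everywhere on $2W$. Moreover, $\delta\lesssim\sqrt\eps\,\ell(W)$ on the orthogonal projection of $W$ to $\{a=0\}$.
\end{lemma}
\begin{proof}
Let $x\in2W$, let $p\in\Omega^c$ be nearest to $x$, and put $u=(x-p)/\delta(x)$. Then $u=\nabla\delta(x)$ wherever $\delta$ is differentiable. For $s=\ell(W)/2$ we have $x-su\in3W$ and $\delta(x-su)=\delta(x)-s$. Hence $s(1-u\cdot\nu)\le2\eps\ell(W)$, which gives the first two claims. The projection $x-a(x)\nu$ is within $|\delta(x)-a(x)|+\delta(x)|u-\nu|$ of $p$, which gives the last.
\end{proof}

\begin{definition}[clusters and cuts]
Fix $\xi_0\in\partial\Omega$. A \emph{cluster} is a finite nonempty family $\sK\subseteq\sW$ with connected union. It is \emph{$\eps$-turning} if $\bigcap_{W\in\sK}\cN_\eps(W)=\varnothing$. It is \emph{long} if, for some integer $k\ge0$, its union meets both $B(\xi_0,2^k)$ and $B(\xi_0,2^{k+1})^c$. An \emph{$\eps$-cut} is a family $\sS\subseteq\sW$ that contains a cube of every $\eps$-turning cluster and of every long cluster.
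\end{definition}

An $\eps$-cut $\sS$ contains every cube that is not $\eps$-flat. Each component of the union of the cubes in $\sW\setminus\sS$ is bounded. Since the sets $\cN_\eps(W)$ are compact, the cubes of such a component have a common vector $\nu\in\cN_\eps(W)$.

\subsection{Uniformly rectifiable sets}\label{s:UR}
A \emph{$\Lambda$-big piece} at scale $r$ is a set of $\Hd$ measure at least $r^d/\Lambda$ that is the image, under a $\Lambda$-Lipschitz map, of a subset of a ball of radius $r$ in $\R^d$. A closed set $E$ with more than one point is \emph{$\Lambda$-uniformly rectifiable} if, for all $x\in E$ and $0<r\le\diam E$, the set $E\cap B(x,r)$ has measure at most $\Lambda r^d$ and contains a $\Lambda$-big piece at scale $r$.

Such a set carries a system $\sD$ of Christ--David cubes. For each $\ell\in2^{\Z}$ with $\ell\le\diam E$, the cubes $Q$ with $\ell(Q)=\ell$ partition $E$ and satisfy $\diam Q\lesssim\ell$ and $\Hd(Q)\simeq\ell^d$.

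\begin{theorem}[bilateral corona decomposition]\label{t:corona}
Let $E$ be $\Lambda$-uniformly rectifiable, $\alpha>0$ and $K>1$. There are disjoint families $S\subseteq\sD$, called regions, and graphs $\Gamma_S$ of $\alpha$-Lipschitz functions over hyperplanes, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $Q\in S$, then each point of $E$ within $K\ell(Q)$ of $Q$ is within $\alpha\ell(Q)$ of $\Gamma_S$, and each point of $\Gamma_S$ within $K\ell(Q)$ of $Q$ is within $\alpha\ell(Q)$ of $E$.
\item Let $\sE$ be the set of $Q\in\sD$ for which the cubes $Q'$ with $\frac12\le\ell(Q')/\ell(Q)\le2$ and $\dist(Q,Q')\le K\ell(Q)$ do not all belong to one region. For every ball $B$,
\[
\sum\{\ell(Q)^d:Q\in\sE,\ Q\cap B\ne\varnothing,\ \ell(Q)\le r_B\}\lesssim_{\Lambda,\alpha,K}\min(r_B,\diam E)^d.
\]
\end{enumerate}
\end{theorem}

The regions and (i) are \cite[Lemma 2.2]{HMM16}. That lemma combines the corona decomposition of \cite{DS91} with the bilateral weak geometric lemma of \cite{DS93}, both valid for all $d\ge1$. Property (ii) holds for any coronization, by \cite[Part I, Lemma 3.27 and (3.28)]{DS93}; see also \cite[Section 5]{Kra}.

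\begin{theorem}[Jones, Katz and Vargas \cite{JKV97}; see also \cite{DS98}]\label{t:JKV}
Let $U\subseteq\R^n$ be bounded and open, with $B(0,1)\subseteq U$ and $\Hd(\partial U)\le M$. Then $\partial U$ meets some $C(M,n)$-Lipschitz graph in a set of $\Hd$ measure at least $c(M,n)>0$.
\end{theorem}

We need only a Lipschitz image in place of the graph. For $n=2$ that version is elementary, since $\partial U$ contains a continuum of length between $2$ and $M$.

\begin{lemma}\label{l:JKV}
Let $X\subseteq\overline B$ be compact with $\Hd(X)\le Mr_B^d$. Suppose that two balls of radius $r_B/M$ lie in different components of $B\setminus X$. Then $X$ contains a $C(M,n)$-big piece at scale $r_B$.
\end{lemma}
\begin{proof}
Take $r_B=1$. Let $f:\mathbb S^n\to\overline B$ be a map, symmetric about the equator, that is a bi-Lipschitz bijection on each closed hemisphere. The two balls lie in different components of $\overline B\setminus X$ too, so $f^{-1}(X)$ separates two caps of radius $\gtrsim1$. Stereographic projection from the center of one cap is bi-Lipschitz off that cap. It sends the component of $\mathbb S^n\setminus f^{-1}(X)$ containing the other cap to an open set of diameter $\lesssim1$ that contains a ball of radius $\gtrsim1$ and has boundary measure $\lesssim1$. Apply Theorem \ref{t:JKV}, pull the resulting set back to the sphere, and apply $f$.
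\end{proof}

\begin{definition}[regular pieces]
A \emph{$\Lambda$-regular piece} is a pair $(U,E)$, where $U$ is bounded and open, $E$ is compact and $\Lambda$-uniformly rectifiable, and $\partial U\subseteq E\subseteq U^c$.
\end{definition}

For such a pair, $\diam U\le\diam E$ and $\Hd(E)\simeq(\diam E)^d$.

\subsection{Thick sets}
A ball that is $\theta$-split for $U$ is $\theta$-split for every open subset of $U$. It follows that the intersection of a $\theta$-thick set with a ball is $\theta$-thick.

\begin{lemma}\label{l:balance}
Let $U$ be open. Suppose that $|U\cap B|\ge\theta|B|$ and that $B$ contains a $\theta$-split ball of radius at least $\theta r_B$. Then there are a ball $B'\subseteq B$ and a union $Z$ of components of $U\cap B'$ such that $\min(|Z|,|B'\setminus Z|)\gtrsim|B|$. Consequently $\Hd(\partial_+U\cap B)\gtrsim r_B^d$.
\end{lemma}
\begin{proof}
Let $B_1$ be the split ball. If $|U\cap B_1|\le|B_1|/2$, take $B'=B$ and $Z=U\cap B$. Otherwise take $B'=B_1$. If some component of $U\cap B_1$ has measure at least $|B_1|/4$, let $Z$ be that component. If not, add components one at a time until their measure first exceeds $|B_1|/4$. The essential boundary of $Z$ in $B'$ lies in $\partial_+U$, so the last claim follows from the relative isoperimetric inequality.
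\end{proof}

\section{Preliminaries on Lipschitz graph domains}\label{s:carve}

We call a set \emph{$C$-tame} if it agrees, up to a Lebesgue null set, with a disjoint union of $10$-Lipschitz graph domains $D$ such that
\[
\sum_{D\subseteq B}(\diam D)^d\le Cr_B^d\qquad\text{for every ball }B.
\]

\subsection{Images of polytopes}
In this subsection, $\Phi:\R^n\to\R^n$ is any map such that $\Phi-\id$ is $\frac1{100}$-Lipschitz. Then $\Phi$ is a homeomorphism and $\Phi^{-1}-\id$ is $\frac1{50}$-Lipschitz.

\begin{lemma}\label{l:convex}
If $V$ is open and convex and $B(c,\rho)\subseteq V\subseteq B(c,4\rho)$, then $\Phi(V)$ is a $10$-Lipschitz graph domain.
\end{lemma}
\begin{proof}
Assume $c=\Phi(c)=0$ and $\rho=1$, so that $D=\Phi(V)\subseteq B(0,5)$. For $y\in D$, $|z|<\frac12$ and $0<t\le1$,
\[
\Phi^{-1}((1-t)y+tz)=(1-t)\Phi^{-1}(y)+t(z+e),\qquad |e|\le\tfrac1{50}(|y|+|z-y|)<\tfrac12 .
\]
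This point lies in $V$. So $D$ is star-shaped with respect to every point of $B(0,\frac12)$. Its gauge $\gamma(x)=\inf\{s>0:x/s\in D\}$ therefore satisfies $\gamma(x+v)\le\gamma(x)+2|v|$, and $\frac15\le\gamma\le2$ on $\mathbb S^d$. The radial function $1/(5\gamma)$ of $D/5$ takes values in $[\frac1{10},1]$ and is $10$-Lipschitz.
\end{proof}

\begin{lemma}\label{l:polytope}
Let $\cV$ be a finite set of unit vectors, and let $P$ be a bounded open convex polytope whose inner normals belong to $\cV$. Then $\Phi(P)$ is $C(\cV)$-tame.
\end{lemma}
\begin{proof}
Write $P=\bigcap_i\{a_i>0\}$, where the affine functions $a_i$ have distinct gradients in $\cV$. Let $100\rho(x)$ be the second smallest of the numbers $a_i(x)$. Then $\rho$ is $\frac1{100}$-Lipschitz. Choose a maximal family of disjoint balls $B(c,\rho(c))\subseteq P$, and let $V_c$ be the set of points of $P$ strictly closer to $c$ than to any other center.

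Let $x\in P$, let $a_i(x)$ be the smallest value, and put $x^*=x+1.1\rho(x)\nabla a_i$. Then $B(x^*,\rho(x^*))\subseteq P$, so this ball meets one of the chosen balls. It follows that some center lies within $3.2\rho(x)$ of $x$. Also, any two centers satisfy $|c-c'|\ge\rho(c)+\rho(c')\ge2\rho(c)-|c-c'|/100$. Hence the $V_c$ are open and convex, they cover almost all of $P$, and
\[
B(c,0.9\rho(c))\subseteq V_c\subseteq B(c,3.6\rho(c)).
\]
By Lemma \ref{l:convex}, each $\Phi(V_c)$ is a $10$-Lipschitz graph domain. For any ball $B$,
\[
\sum_{V_c\subseteq B}\rho(c)^d\lesssim\int_{P\cap B}\frac{dx}{\rho}\lesssim\sum_{i\neq j}\int_{P\cap B}\frac{dx}{\max(a_i,a_j)}.
\]
If $\nabla a_i$ and $\nabla a_j$ are independent, use $a_i,a_j$ as two of the coordinates to see that the last integral is $\lesssim_{\cV}r_B^d$. If they are opposite, then $P$ lies in a slab of some width $h$ on which $\max(a_i,a_j)\ge h/2$, and $|P\cap B|\lesssim hr_B^d$. This gives the same bound.
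\end{proof}

\subsection{Carving up columns}
Fix $\eta=1/(300\sqrt d)$. In the rest of Section \ref{s:carve}, points of $\R^n$ are written $(x,s)\in\R^d\times\R$ when convenient. We discard the null set of $x\in\R^d$ having a dyadic rational coordinate, so that dyadic cubes in $\R^d$ are nested or disjoint.

A \emph{box} over a dyadic cube $I\subseteq\R^d$ is a set $\{(x,s):x\in I,\ g(x)<s<f(x)\}$, where $f,g$ are $\eta$-Lipschitz and $\ell(I)\le f-g\le C\ell(I)$. Let $H$ be any value of $f-g$. The box is the image of $I\times(0,H)$ under
\[
(x,s)\mapsto\big(x,\ g(x)+s(f-g)(x)/H\big).
\]
This map differs from the identity by a $3\eta\sqrt d$-Lipschitz function in the last coordinate, which we may extend to $\R^n$. So boxes are uniformly tame by Lemma \ref{l:polytope}.

\begin{lemma}\label{l:column}
Let $F\subseteq\R^d$ be a dyadic cube with disjoint dyadic subcubes $F_k$. Put $\ell^*(y)=\ell(F_k)$ for $y\in F_k$, and $\ell^*=0$ elsewhere. Let $b:F\to\R$ be constant on each $F_k$, and suppose that $\ell(F)\le t-b\le K\ell(F)$ for some $t\in\R$ and
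\begin{equation}\label{e:floor}
b(y)-b(x)\le\frac\eta2|x-y|+K\ell^*(y)\qquad(x,y\in F).
\end{equation}
Then $T=\{(x,s):x\in F,\ b(x)<s<t\}$ is $C(K,d)$-tame.
\end{lemma}
\begin{proof}
For a dyadic cube $I\subseteq F$, either $b$ is constant on $I$ or $\ell^*\le\ell(I)$ on $I$. So \eqref{e:floor} gives
\begin{equation}\label{e:osc}
\sup_Ib-\inf_Ib\lesssim\ell(I).
\end{equation}
Define $g_I(x)=\sup_{y\in I}\big(b(y)-\eta|x-y|\big)$. This function is $\eta$-Lipschitz, and $b\le g_I\le\sup_Ib$ on $I$.

We define a family of \emph{tiles}, starting with $F$. The \emph{children} of a tile $I$ are the maximal dyadic cubes $I'\subseteq I$ with
\[
\inf_{I'}g_I-\sup_{I'}b\ge\ell(I'),
\]
and they are tiles in turn. They are proper subcubes of $I$, and by \eqref{e:osc} they partition $\{x\in I:g_I(x)>b(x)\}$. On a child $I'$ we have $g_I-g_{I'}\ge\ell(I')$. We also have $g_I-g_{I'}\lesssim\ell(I')$ there, by \eqref{e:osc} and because the dyadic parent of $I'$ fails the displayed condition. So $\{x\in I',\ g_{I'}<s<g_I\}$ is a box. To the tile $F$ we assign the box $\{x\in F,\ g_F<s<t\}$.

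The tiles containing a point $x$ form a decreasing sequence $I_0\supset I_1\supset\cdots$. Either it ends with $g_{I_m}(x)=b(x)$, or $g_{I_m}(x)\to b(x)$ by \eqref{e:osc}. So the boxes partition $T$ up to a null set.

Next we count tiles. For each step $I_m\supset I_{m+1}$ we have $g_{I_m}(x)>g_{I_{m+1}}(x)\geq b(x)$. Hence there is $y\in I_m\setminus I_{m+1}$ with $b(y)-\eta|x-y|>b(x)$. By \eqref{e:floor}, $y$ lies in some $F_k$, and $x\in F_k^*:=(1+4K/\eta)F_k$. Since $b$ is not constant on $I_m$, we have $F_k\subseteq I_m$. Since $F_k\not\subseteq I_{m+1}$, different steps give different indices $k$. Thus, for any dyadic cube $J$, the number of tiles $I\subseteq J$ containing $x$ is at most $1+\sum_{F_k\subseteq J}\mathbf 1_{F_k^*}(x)$. Integrating gives
\begin{equation}\label{e:tiles}
\sum_{\text{tiles }I\subseteq J}\ell(I)^d\lesssim\ell(J)^d.
\end{equation}

Finally, subdivide each box as a tame set, and let $B$ be a ball of radius $r$. A box over $I$ that meets $B$ contributes $\lesssim\min(r,\ell(I))^d$ to the sum in the definition of tameness. Boxes with $\ell(I)\le r$ contribute $\lesssim r^d$ in total by \eqref{e:tiles}. Each of the others occupies volume $\gtrsim r^n$ in $2B$, so there are boundedly many of them.
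\end{proof}

\subsection{From cuts to decompositions}
We now fix $\eps_0=\eps_0(d)\le\eta^2/128$, small enough for the last step in the proof of Lemma \ref{l:spheres}.

\begin{proposition}\label{p:carve}
Let $\sS$ be an $\eps_0$-cut. Then $\Omega$ has a $10$-Lipschitz decomposition $\{\Omega_j\}$ such that, for some $C=C(d)$ and every boundary ball $B$,
\begin{equation}\label{e:carve}
\sum_j\Hd(\partial\Omega_j\cap B)\lesssim w(\sS(CB))+r_B^{-1}|\Omega\cap CB|.
\end{equation}
If instead $B=B(y,r)$ with $r\le\delta(y)/100$, the left side is $\lesssim r^d$.
\end{proposition}
\begin{proof}
\emph{Step 1: directions.} Fix a finite $\sqrt{\eps_0}$-dense subset of $\mathbb S^d$. By Lemma \ref{l:flat}, we can label each component of the union of $\sW\setminus\sS$ with a vector $\nu$ from this set so that $|\nabla\delta-\nu|\le4\sqrt{\eps_0}$ almost everywhere on $2W$, for each cube $W$ of the component. Let $O_\nu$ be the union of the components labeled $\nu$. Then
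\begin{equation}\label{e:increase}
\text{$\delta$ increases at rate at least $1-8\eps_0$ along segments in $O_\nu$ with direction $\nu$.}
\end{equation}
For each $\nu$, fix orthonormal coordinates with $e_n=\nu$. Put $N=100/\eta$. The \emph{fine cubes} for $\nu$ are the maximal closed dyadic cubes $R$ in these coordinates with $\dist(R,\Omega^c)\ge N\diam R$. On such a cube, $N\diam R\le\delta\le(2N+2)\diam R$. A fine cube that meets $W\in\sW$ lies in $2W$ and has size comparable to that of $W$. We call a fine cube for $\nu$ \emph{selected} if it lies in $O_\nu$.

\emph{Step 2: polytopes.} If $W\in\sW$ neither belongs to $\sS$ nor touches a cube of $\sS$, then $2W$ lies in one $O_\nu$, so $W$ is covered by selected cubes. Cut every other $W$ along the face hyperplanes of the boundedly many selected cubes that meet it. Keep the resulting polytopes that do not lie in selected cubes. Their normals belong to a finite set depending only on $d$, so they are uniformly tame by Lemma \ref{l:polytope}.

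\emph{Step 3: columns.} Fix $\nu$ and use its coordinates. A \emph{ceiling} is a horizontal $d$-dimensional face $F\times\{t\}=R\cap R'$ shared by a selected cube $R$ below and an unselected fine cube $R'$ above. For $x\in F$, let $b(x)$ be the infimum of those $s$ for which $\{x\}\times[s,t]$ is covered by selected cubes. The corresponding \emph{column} is $T=\{(x,s):x\in F,\ b(x)<s<t\}$.

A point moving upward from a selected cube stays in a bounded component of $O_\nu$, and by \eqref{e:increase} it stays away from $\partial\Omega$. It therefore leaves the selected cubes through a ceiling. So the columns partition the union of the selected cubes, up to a null set.

We check the hypotheses of Lemma \ref{l:column}. We have $\ell(F)\simeq\ell(R)$, and \eqref{e:increase} gives
\[
\ell(F)\le t-b\le3N\diam R.
\]
Let $x\in F$ and $b(x)\le s<t$, with $\delta(x,s)>0$. By \eqref{e:increase}, all fine cubes meeting $\{x\}\times[s,t]$ have side length $\gtrsim\delta(x,s)$. Let $J\ni x$ be the dyadic cube in $\R^d$ whose side length is the least of these. Then $J\subseteq F$, and for every $y\in J$ the segment $\{y\}\times[s,t]$ meets the same fine cubes. This has two consequences.
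\begin{enumerate}[label=(\alph*)]
\item If $T$ meets the interior of a fine cube $R_1$, then $|T\cap R_1|\gtrsim|R_1|$.
\item Let $F_k$ be the maximal dyadic subcubes of $F$ on which $b$ is constant. Then $\delta(y,b(y))\lesssim\ell^*(y)$ for all $y\in F$.
\end{enumerate}
Now let $x,y\in F$ with $u=b(y)-b(x)>0$. Put $v=|x-y|$, $h=\delta(y,b(y))$ and $s=2v/\eta$. If $b(y)+s\le t$, then
\[
(1-8\eps_0)(u+s)\le\delta(x,b(y)+s)\le h+\sqrt{s^2+v^2}\le h+s+\frac{\eta v}4 .
\]
Since $8\eps_0s\le\eta v/8$, this gives $u\le\frac43h+\frac\eta2v$. If $b(y)+s>t$, then $h\ge\delta(y,t)-s\ge\frac N2\diam R$, and so $u\le t-b(x)\le6h$. With (b), this proves \eqref{e:floor}. Hence the columns are uniformly tame.

An open set that lies in a column up to a null set lies in $\Omega$. Indeed, if it contains $B(z,2s)$, then \eqref{e:increase} gives $\delta\ge s/2$ almost everywhere on $B(z,s)$.

\emph{Step 4: counting.} Call the polytopes and columns \emph{blocks}. Subdividing them gives disjoint $10$-Lipschitz graph domains $\Omega_j\subseteq\Omega$ that cover almost all of $\Omega$. The cube $R'$ above a ceiling meets a cube of $\sS$, since otherwise it would lie in $O_\nu$. So we can attach each block $X$ to a cube $W_X\in\sS$ that meets this $R'$, or that touches the Whitney cube containing $X$ if $X$ is a polytope. Then $X\subseteq CW_X$, and boundedly many blocks are attached to each cube.

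Let $B$ be any ball and $r=r_B$. If $\diam\Omega_j\ge r$, then $\Hd(\partial\Omega_j\cap B)\lesssim r^{-1}|\Omega_j\cap2B|$. The other domains that meet $B$ lie in $2B$. By tameness,
\begin{equation}\label{e:count}
\sum_j\Hd(\partial\Omega_j\cap B)\lesssim r^{-1}|\Omega\cap2B|+\sum_{X\cap2B\ne\varnothing}\min(r,\ell(W_X))^d .
\end{equation}
Suppose $B=B(y,r)$ with $r\le\delta(y)/100$. Then $2B$ meets boundedly many Whitney cubes and fine cubes, and so boundedly many blocks, by (a). This proves the last assertion. It also shows that $\sum(\diam\Omega_j)^d$, over the domains that meet $B$, is finite. By Lemma \ref{l:density}, the closures of the $\Omega_j$ cover $\Hd$-almost all of $\Omega$.

Suppose $B$ is a boundary ball, and let $C_1(d)$ be large. Blocks with $\ell(W_X)\le C_1r$ contribute $\lesssim w(\sS(CB))$ to \eqref{e:count}. Any other block that meets $2B$ is a column $T$ with $\delta\ge10r$ on its ceiling. If $(x,s)\in T\cap2B$, then $\{x\}\times[s+r,s+2r]$ lies in $T$, and $r/2\le\delta\le4r$ on this segment. By (a), $r^d\lesssim r^{-1}|T\cap CB|$. Summing over these disjoint columns proves \eqref{e:carve}.
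\end{proof}

\section{Controlling the change in the gradient of the distance function}\label{s:covers}

\begin{proposition}\label{p:cover}
Let $0<\eps<1$, and let $(U_i,E_i)$ be countably many $\Lambda$-regular pieces with $U_i\subseteq\Omega$. Put $\sigma=\sum_i\Hd|_{E_i}$. There is a family $\sS\subseteq\sW$ such that:
\begin{enumerate}[label=(\roman*)]
\item $w(\sS(B))\lesssim_{\Lambda,\eps}\sigma(5B)$ for every boundary ball $B$;
\item $\sS$ meets every $\eps$-turning cluster that has a cube $W$ with $|W\cap\bigcup_iU_i|\ge|W|/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tau>0$ be small in terms of $\Lambda,\eps,d$. Call $W$ \emph{crowded} if $\sigma(5W)\ge\tau\ell(W)^d$. By lower regularity,
\begin{equation}\label{e:crowded}
\text{if $E_i$ meets $4W$ and $\diam E_i\ge\ell(W)/4$, then $W$ is crowded.}
\end{equation}
Let $\sS_1$ be the set of $W$ such that $B(x_W,2\delta(x_W))$ meets a crowded cube $W'$ with $\ell(W')\ge\tau\ell(W)$. It includes the crowded cubes. Each $W'$ serves boundedly many $W$, all of comparable size. If $W$ meets a boundary ball $B$, then $5W'\subseteq5B$. The bounded overlap of the cubes $5W'$ gives (i) for $\sS_1$.

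Apply Theorem \ref{t:corona} to each $E_i$, with $K(d)$ large and $\alpha$ small in terms of $\eps$ and $d$, and write $\sE_i$ for the exceptional family. Whenever $4W\subseteq U_i$, choose a cube $Q_i(W)$ of $E_i$ with side length $\ell(W)$ that contains a point of $E_i$ nearest to $x_W$. That point is within $\delta(x_W)$ of $x_W$, so $W\mapsto Q_i(W)$ is boundedly many-to-one. Let $\sS_2$ be the set of $W$ such that $4W\subseteq U_i$ and $Q_i(W)\in\sE_i$ for some $i$. If $W$ meets a boundary ball $B$, then $Q_i(W)$ meets $3B$. So the cubes of $\sS_2(B)$ that come from a given $i$ have weight
\[
\lesssim\min(r_B,\diam E_i)^d\lesssim\Hd(E_i\cap4B).
\]
Hence $\sS=\sS_1\cup\sS_2$ satisfies (i).

Let $\sK$ be a cluster disjoint from $\sS$, with a cube $W_0$ that is at least half covered. We must show that $\sK$ is not $\eps$-turning. By \eqref{e:crowded}, each $E_i$ that meets $4W_0$ lies in $5W_0$ and has diameter less than $\ell(W_0)$. The corresponding sets $U_i$ have total volume $\lesssim\ell(W_0)\sigma(5W_0)\le\tau|W_0|$. So some $U_i$ meets $W_0$ while $E_i$ misses $4W_0$, and then $4W_0\subseteq U_i$. Fix this $i$. If $4W\subseteq U_i$ and $W'\in\sK$ touches $W$, then \eqref{e:crowded} shows that $E_i$ misses $4W'$, so $4W'\subseteq U_i$. Thus $4W\subseteq U_i$ for all $W\in\sK$.

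We claim that
\begin{equation}\label{e:compare}
0\le\delta(x)-\dist(x,E_i)\le\tfrac12\eps\ell(W)\qquad(W\in\sK,\ x\in3W).
\end{equation}
The first inequality holds because $U_i\subseteq\Omega$. If the second fails, a point $p\in E_i$ nearest to $x$ has $\frac12\eps\ell(W)<\delta(p)\le2\delta(x)$ and lies in $B(x_W,2\delta(x_W))$. The Whitney cube $W'\ni p$ then has $\tau\ell(W)\le\ell(W')\le5\ell(W)$. Since $\diam E_i\ge4\ell(W)$, it is crowded by \eqref{e:crowded}. This contradicts $W\notin\sS_1$.

Since $\sK$ avoids $\sS_2$, the cubes $Q_i(W)$ for $W\in\sK$ all lie in one region $S$. By Theorem \ref{t:corona}(i), $|\dist(\cdot,E_i)-\dist(\cdot,\Gamma_S)|\le\alpha\ell(W)$ on each $3W$. In particular, the connected union of the cubes $3W$ lies on one side of $\Gamma_S$. Let $\nu$ be the unit normal to the base hyperplane of $\Gamma_S$ that points to this side. On $3W$, the function $\dist(\cdot,\Gamma_S)$ is within $C\alpha\ell(W)$ of the height above $\Gamma_S$ in the direction $\nu$. That height is within $C\alpha\ell(W)$ of an affine function with gradient $\nu$. By \eqref{e:compare}, $\nu\in\cN_\eps(W)$ for every $W\in\sK$.
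\end{proof}

\section{Covering thick sets by regular pieces}\label{s:thick}

\begin{proposition}\label{p:thick}
Let $\Omega$ be bounded and $\theta$-thick, with $\Hd(\partial_+\Omega)<\infty$. There is $\Lambda=\Lambda(\theta,d)$ such that, for every $s>0$, one can find finitely many $\Lambda$-regular pieces $(U_i,E_i)$ with $U_i\subseteq\Omega$ and
\[
\Big|\Omega\setminus\bigcup_iU_i\Big|<s,\qquad \sum_i\Hd(E_i)\lesssim_\theta\Hd(\partial_+\Omega).
\]
\end{proposition}

\subsection{Approximation by grid cells}
The next lemma is a grid version of an approximation theorem of Chen, Li and Torres \cite[Theorem 3.1]{CLT20}, and the proof follows theirs.

\begin{lemma}\label{l:grid}
For every $s>0$ there are a cubical grid and a finite union $G_1\subseteq\Omega$ of its closed cells such that $G_1\supseteq\{\delta>3s\}$ and $\Per(G_1)\lesssim\Hd(\partial_+\Omega)$.
\end{lemma}
\begin{proof}
We have $0<\Per(\Omega)\le\Hd(\partial_+\Omega)$. Cover $\partial_+\Omega$ by boundary balls of radius less than $s$ with $\sum r_B^d\lesssim\Hd(\partial_+\Omega)$. Each remaining point of $\partial\Omega$ is the center of a ball $B$ with $r_B<s$ and $|\Omega\cap B|\le|B|/2$. For such a ball, the trace and Poincar\'e inequalities give
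\[
\Hd(\Omega\cap\partial B)\lesssim\Per(\Omega;B)+r_B^{-1}|\Omega\cap B|\lesssim\Per(\Omega;B).
\]
By Besicovitch's theorem, a subfamily of these balls with bounded overlap covers the remaining points. From the two families choose a finite cover $\{B_i\}$ of $\partial\Omega$, and let $G=\Omega\setminus\bigcup_i\overline{B_i}$. Then $\{\delta\ge2s\}\subseteq G$, $\overline G\subseteq\Omega$, and
\[
\Per(G)\le\sum_i\Hd(\Omega\cap\partial B_i)\lesssim\Hd(\partial_+\Omega).
\]
Take a grid of small mesh $h$, and let $G_1$ be the union of the cells whose centers lie in $G$. The mean of $\Per(G_1)$ over translations of the grid is $\sum_kh^{-1}|G\,\triangle\,(G+he_k)|\le n\Per(G)$. So some translation works.
\end{proof}

Rescale so that the cells are unit cubes. We identify a set of cells $H$ with its union. Then $\partial H$ is the union of the faces that separate a cell of $H$ from a cell not in $H$, and $\Per(H)$ is the number of these \emph{boundary faces}.

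For a vertex $z$ and an integer $m\ge1$, put $Q(z,m)=z+(-m,m)^n$. Let $p_H(z,m)$ be the number of boundary faces that belong to cells of $H$ in $Q(z,m)$. Let $q_H(z,m)$ be the number of faces in $\partial Q(z,m)$ with cells of $H$ on both sides. The cells of $H$ in $Q(z,m)$ form a set of perimeter $p_H+q_H$, and removing them from $H$ changes the number of boundary faces by $q_H-p_H$.

\begin{lemma}\label{l:growth}
Let $z$ be a vertex of a cell of $H$, and suppose $p_H(z,m)\le2q_H(z,m)$ for $1\le m<m_1$. Then $|H\cap Q(z,m)|\gtrsim_d m^n$ for $1\le m\le m_1$.
\end{lemma}
\begin{proof}
Put $V(m)=|H\cap Q(z,m)|$, so that $V(1)\ge1$. For $m<m_1$, the isoperimetric inequality gives
\[
V(m)^{d/n}\lesssim p_H+q_H\le3q_H\le3\big(V(m+1)-V(m)\big).
\]
Induction now gives $V(m)\ge cm^n$ for a small $c(d)>0$.
\end{proof}

\subsection{The minimization}
\begin{proof}[Proof of Proposition \ref{p:thick}]
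Take $G_1$ from Lemma \ref{l:grid}, with $|\Omega\setminus G_1|<s$. For a set $H$ of cells contained in $\Omega$, let $\Cost(H)$ be the infimum of $\sum_i\Hd(E_i)$ over finite families of $\Lambda$-regular pieces with $U_i\subseteq\Omega$ that cover almost all of $H$. This is finite when $\Lambda$ is large, since single cells are pieces. It is monotone and subadditive in $H$. Among the finitely many sets $G$ of closed cells contained in $\Omega$, choose one that minimizes
\[
J(G)=\Per(G)+\kappa\Cost(G_1\setminus G).
\]
We will show that $G$ is empty if $\Lambda$ is large and $\kappa>0$ is small, in terms of $\theta$ and $d$. Then $\kappa\Cost(G_1)\le J(G_1)=\Per(G_1)$, which proves the proposition. The implicit constants below do not depend on $\Lambda$ or $\kappa$.

Suppose $G\ne\varnothing$. Let $m_0$ be the least integer such that $p_G(z_0,m_0)>2q_G(z_0,m_0)$ for some vertex $z_0\in\partial G$. It exists because $q_G=0$ for large $m$. We record three estimates.

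First, for any vertex $z\in\partial G$ and $m<m_0$ we have $\Hd(\partial G\cap Q(z,m))\le2q_G(z,m)\lesssim m^d$. Covering a ball by boundedly many such cubes, or by boundedly many cells if $r\lesssim1$, we get
\begin{equation}\label{e:upper}
\Hd(\partial G\cap B(x,r))\lesssim r^d\qquad(x\in\R^n,\ r\le4nm_0).
\end{equation}
Second, Lemma \ref{l:growth} gives
\begin{equation}\label{e:inner}
|G\cap Q(z,m)|\gtrsim m^n\qquad(z\in\partial G\text{ a vertex},\ m\le m_0).
\end{equation}
Third, adding cells contained in $\Omega$ to $G$ cannot increase the second term of $J$, so it cannot decrease the perimeter. If $H$ is the set of cells not in $G$, this means that $p_H(z,m)\le q_H(z,m)$ whenever $\overline{Q(z,m)}\subseteq\Omega$. By Lemma \ref{l:growth},
\begin{equation}\label{e:outer}
|Q(z,m)\setminus G|\gtrsim m^n\qquad(z\in\partial G\text{ a vertex},\ \overline{Q(z,m)}\subseteq\Omega).
\end{equation}

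\smallskip
\noindent\textbf{Claim.} For $x\in\partial G$ and $0<r\le m_0$, the set $\partial G\cap B(x,r)$ contains a $C(\theta,d)$-big piece at scale $r$.
\smallskip

For $r\le8\sqrt n$, part of a face will do. For larger $r$ put $B=B(x,r)$, and choose a vertex $z\in\partial G$ and $m\simeq r$ with $\overline{Q(z,m)}\subseteq\frac12B$. By \eqref{e:inner}, $|G\cap B|\gtrsim|B|$. If $\overline{Q(z,m)}\subseteq\Omega$, then \eqref{e:outer} shows that $B$ is $c$-split for $\inte G$. Otherwise $\frac12B$ contains a point of $\Omega^c$. Then $B$ contains a ball of radius at least $\theta r/2$ that is $\theta$-split for $\Omega$, and hence for $\inte G$.

In both cases Lemma \ref{l:balance} applies to $\inte G$. It gives $\Hd(\partial G\cap B)\gtrsim r^d$. It also gives a ball $B'\subseteq B$ and a union $Z$ of components of $B'\setminus\partial G$ with $|Z|,|B'\setminus Z|\gtrsim r^n$.

The lower bound on $\Hd(\partial G\cap B)$ now holds at all points of $\partial G$ and all scales up to $m_0$. With \eqref{e:upper}, it shows that the $\tau r$-neighborhood of $\partial G$ meets $B$ in a set of volume $\lesssim\tau r^n$, for $0<\tau<1$. Taking $\tau$ small, we find balls of radius $\simeq r$ in $Z$ and in $B'\setminus Z$ that miss $\partial G$. Lemma \ref{l:JKV} now proves the claim.

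Put $Q_0=Q(z_0,m_0)$ and
\[
U=Q_0\cap\inte G,\qquad E=\partial Q_0\cup(Q_0\cap\partial G).
\]
If $x\in E$ and $r\le\diam E$, then $B(x,r/2)$ either meets $\partial Q_0$ or lies in $Q_0$. In the first case a face of $Q_0$ provides a big piece in $B(x,r)$, and in the second the claim does. With \eqref{e:upper}, this shows that $(U,E)$ is a $C(\theta,d)$-regular piece with $\Hd(E)\lesssim m_0^d$. Take $\Lambda$ to be at least this constant.

At $(z_0,m_0)$, the isoperimetric inequality and \eqref{e:inner} give $p_G+q_G\gtrsim m_0^d$. Since $p_G>2q_G$, also $p_G-q_G\gtrsim m_0^d$. So removing the cells in $Q_0$ from $G$ changes $J$ by at most $-cm_0^d+C\kappa m_0^d$. This is negative for small $\kappa$, which contradicts minimality.
\end{proof}

\section{The proof of Theorem \ref{t:A}}\label{s:A}

\subsection{Making an open set thick}
For $W\in\sW$ put $B_W=B(x_W,3\delta(x_W))$. In this subsection, flat means $\eps_0$-flat.

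\begin{lemma}\label{l:spheres}
For any ball $B_0$, the set
\[
U=(\Omega\cap B_0)\setminus\bigcup\{\partial B_W:W\text{ is not flat},\ B_W\subseteq B_0\}
\]
is open and $\theta(d)$-thick, and $\Hd(\partial_+U\cap B_0)\lesssim\mu_{\eps_0}(B_0)$.
\end{lemma}
\begin{proof}
On $\partial B_W$ we have $\delta\le4\delta(x_W)$, so the removed spheres are locally finite in $\Omega$. Hence $U$ is open, and $\partial_+U\cap B_0$ is covered by $\partial_+\Omega$ and these spheres. This gives the measure estimate.

Let $\zeta\notin U$ and $r>0$. We look for a split ball of radius $\gtrsim r$ in $B(\zeta,r)$. If $B(\zeta,r/2)\not\subseteq B_0$, there is a ball of radius $r/4$ in $B(\zeta,r)\setminus B_0$, and we are done. So assume $B(\zeta,r/2)\subseteq B_0$, and put $s=r/100$. If $\zeta$ lies on a removed sphere of radius at least $s$, that sphere splits $B(\zeta,s)$. Otherwise there is $\xi\in\Omega^c$ with $|\xi-\zeta|\le2s$. Note that $B_W\subseteq B_0$ whenever $2W$ meets $B(\xi,6s)$.

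\smallskip
\noindent\textbf{Claim.} If $V\subseteq U\cap B(\xi,5s)$ is connected and $0<20\tau<\diam V$, there is a continuous map $\phi:V\to\{\delta\ge\tau/2\}$ that moves each point by at most $\tau$.
\smallskip

Choose $\nu_W\in\cN_{\eps_0}(W)$ if $W$ is flat, and put $\nu_W=0$ otherwise. Let $X=\sum_W\psi_W\nu_W$, where $\{\psi_W\}$ is a smooth partition of unity on $\Omega$ with $\psi_W$ supported in the interior of $2W$. Then $|X|\le1$. Let $y(t)$ be the flow line of $X$ starting at $y\in V$, and put $\phi(y)=y(\tau)$. If $\delta(y)\ge2\tau$, this is defined and $\delta(\phi(y))\ge\tau$.

Suppose $\delta(y)<2\tau$. We show that $\delta(y(t))\ge\delta(y)+t/2$ for $0\le t\le\tau$, which also keeps the flow line inside $\Omega$. Assume this holds up to a time $t<\tau$, and let $y(t)\in2W$. Then $|y(t)-x_W|\le\delta(x_W)/10$, so
\[
|y-x_W|\le2\delta(y(t))+\delta(x_W)/10<3\delta(x_W),\qquad 0.9\,\delta(x_W)\le\delta(y(t))<3\tau .
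\]
Thus $y\in B_W$ and $\diam B_W<20\tau$. The connected set $V$ must then meet $\partial B_W$, so $W$ is flat. This holds for every $W$ with $y(t)\in2W$. By Lemma \ref{l:flat}, $\nabla\delta\cdot X(y(t))\ge1-4\eps_0>\frac12$ almost everywhere near $y(t)$. So the inequality persists beyond $t$, and the claim follows.

If $B(\xi,s)$ is $\frac12$-split for $U$, we are done. Otherwise some component of $U\cap B(\xi,s)$ has diameter greater than $s/2$. The claim with $\tau=s/50$ gives $x\in B(\xi,2s)$ with $\delta(x)\ge s/100$. Let $W\ni x$ be a Whitney cube, so that $\ell:=\ell(W)\simeq s$. If $W$ is not flat, then $\partial B_W$ splits $2B_W\subseteq B(\zeta,r)$.

Suppose $W$ is flat, with affine function $a$. Let $c$ be the projection of $x_W$ to $\{a=0\}$, and let $B'=B(c,\ell/4)\subseteq B(\xi,5s)$. If $B'$ is not $\theta$-split, for a small $\theta(d)$, then some component $V$ of $U\cap B'$ meets both $\{a>\ell/8\}$ and $\{a<-\ell/8\}$. Apply the claim with $\tau=\ell/100$. The connected set $\phi(V)\subseteq B(c,\ell/2)$ meets $\{a=0\}$, at a point where $\delta\ge\ell/200$. That point lies in the projection of $W$, where $\delta\lesssim\sqrt{\eps_0}\,\ell$ by Lemma \ref{l:flat}. This is a contradiction for small $\eps_0(d)$.
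\end{proof}

\subsection{Cuts of least weight}
We say that a Borel measure $\sigma$ \emph{$\theta$-controls} $\Omega$ if, for every boundary ball $B_0$, there is a $\theta$-thick open set $U\subseteq\Omega\cap B_0$ with
\[
|(\Omega\cap B_0)\setminus U|=0\qquad\text{and}\qquad\Hd(\partial_+U\cap B_0)\le\sigma(B_0).
\]

\begin{proposition}\label{p:cut}
If $\sigma$ $\theta$-controls $\Omega$, there is an $\eps_0$-cut $\sS$ such that, for every boundary ball $B$,
\[
w(\sS(B))+r_B^{-1}|\Omega\cap B|\lesssim_\theta\sigma(100B).
\]
\end{proposition}
\begin{proof}
Let $x\in\Omega$, and let $\xi\in\partial\Omega$ be nearest to $x$. Apply Lemma \ref{l:balance} to the set $U$ given for $B_0=B(\xi,2\delta(x))$. This gives $\sigma(B(x,3\delta(x)))\gtrsim\delta(x)^d$. For any $y$, the integral of $|\cdot-y|^{-1}$ over a ball of radius $\rho$ is $\lesssim\rho^d$. So the $5r$ covering theorem, applied to the balls $B(x,3\delta(x))$, gives
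\begin{equation}\label{e:volume}
\int_{\Omega\cap B}\frac{dx}{|x-y|}\lesssim\sigma(4B)\qquad(B\text{ a boundary ball},\ y\in\R^n).
\end{equation}
In particular, $r_B^{-1}|\Omega\cap B|\lesssim\sigma(4B)$.

Next, a cube $W$ meets $\partial B(\zeta,t)$ only for $t$ in an interval of length at most $\diam W$. By averaging, for each $\zeta\in\partial\Omega$ and $s>0$ there is $t\in(s,2s)$ with
\begin{equation}\label{e:sphere}
w\big(\sW(\partial B(\zeta,t))\big)\lesssim s^{-1}|\Omega\cap B(\zeta,3s)|.
\end{equation}

Call a cluster \emph{forbidden} if it is $\eps_0$-turning or long. Let $\sF_1\subseteq\sF_2\subseteq\cdots$ be finite families with union $\sW$. Let $\sS_m\subseteq\sF_m$ have least weight among the subfamilies that meet every forbidden cluster contained in $\sF_m$. Along a subsequence, the indicator functions of the $\sS_m$ converge at each cube. The limit $\sS$ is an $\eps_0$-cut, because clusters are finite. By Fatou's lemma it suffices to bound $w(\sS_m(B))$ uniformly in $m$.

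Fix $m$ and a boundary ball $B=B(\xi,r)$ with $\sigma(100B)<\infty$. Choose $t\in(r,2r)$ as in \eqref{e:sphere}. Let $\sT=\sW(\partial B(\xi,t))$, and let $\sI$ be the set of cubes contained in $B(\xi,t)$. Then $w(\sT)\lesssim\sigma(100B)$. We construct a family $\sS^*$ of weight $\lesssim\sigma(100B)$ that meets every forbidden cluster in $\sF_m\cap\sI$.

\emph{Turning clusters.} Take the set $U$ given for $B_0=2B$, and put $U'=U\cap B(\xi,t)$. It is $\theta$-thick, and
\[
\Hd(\partial_+U')\le\Hd(\partial_+U\cap2B)+\Hd(\Omega\cap\partial B(\xi,t))\lesssim\sigma(2B)+w(\sT).
\]
Proposition \ref{p:thick}, applied to $U'$, gives regular pieces in $\Omega$ that cover at least half of each cube of $\sF_m\cap\sI$, with $\sum_i\Hd(E_i)\lesssim\sigma(100B)$. Proposition \ref{p:cover}, applied to $\Omega$ and these pieces, gives a family of total weight $\lesssim\sigma(100B)$ that meets every $\eps_0$-turning cluster in $\sF_m\cap\sI$.

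\emph{Long clusters.} If a cluster in $\sI$ is long with index $k$, then $2^k\le4r$ and $|\xi-\xi_0|\le6r$. For each such $k$, choose $t_k\in(2^k,2^{k+1})$ by \eqref{e:sphere} with $\zeta=\xi_0$. The cubes that meet the spheres $\partial B(\xi_0,t_k)$ meet all these clusters. By \eqref{e:volume}, their weight is
\[
\lesssim\sum_k2^{-k}|\Omega\cap B(\xi_0,3\cdot2^k)|\lesssim\int_{\Omega\cap18B}\frac{dx}{|x-\xi_0|}\lesssim\sigma(100B).
\]
Let $\sS^*$ be the union of the two families.

A cluster that avoids $\sT$ is contained in $\sI$ or disjoint from $\sI$. So $(\sS_m\setminus\sI)\cup((\sT\cup\sS^*)\cap\sF_m)$ meets every forbidden cluster in $\sF_m$. By minimality, $w(\sS_m\cap\sI)\le w(\sT)+w(\sS^*)$. Since $\sW(B)\subseteq\sI\cup\sT$, this finishes the proof.
\end{proof}

\subsection{Surface area bounds}
\begin{proof}[Proof of Theorem \ref{t:A}]
By Lemma \ref{l:spheres}, a constant multiple of $\mu_{\eps_0}$ $\theta(d)$-controls $\Omega$. Propositions \ref{p:cut} and \ref{p:carve} give (i).

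For (ii), apply Proposition \ref{p:cover} to the pieces $(D_i,\partial D_i)$. A cube that is not $\eps$-flat is by itself an $\eps$-turning cluster, so it belongs to $\sS$. This bounds the sum in $\mu_\eps(B)$ by $C\sum_i\Hd(\partial D_i\cap5B)$, which we may assume is finite. If $D_i$ meets $B$, then so does $\partial D_i$, since the center of $B$ is not in $D_i$. Hence $\Hd(\partial D_i\cap2B)\gtrsim\min(r_B,\diam D_i)^d$, and $\sum(\diam D_i)^d$ over these $i$ is finite. By Lemma \ref{l:density}, $\Hd$-almost every point of $\partial_+\Omega\cap B$ lies in some $\partial D_i$. This proves (ii).

For the last statement, let $r_B\to\infty$ and use $\mu_{\eps_0}\le\mu_\eps$.
\end{proof}

\section{The proofs of Theorems \ref{t:B} and \ref{t:C}}\label{s:BC}

\subsection{Acyclic sets}
\begin{lemma}\label{l:acyclic}
A $\lambda$-acyclic open set is $\theta(\lambda,d)$-thick.
\end{lemma}
\begin{proof}
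Suppose $0\notin\Omega$. Give $Q=[-M,M]^n$ its structure as a complex of unit cubes, where $M(\lambda,d)$ is a large integer. By translation and scaling, it suffices to show that $B(v,2)$ is $\theta$-split for some vertex $v$ of $Q$, with $\theta=2^{-n}/(2n+2)$.

Suppose not. Then for each vertex $v$, some component $V_v$ of $\Omega\cap B(v,2)$ has measure greater than $(1-\theta)|B(v,2)|$. By the choice of $\theta$, there is a point $\phi(v)\in B(v,1)$ that lies in $V_v$ and in $V_{v'}$ for all neighbors $v'$ of $v$. For an edge $e$ from $v$ to $v'$, let $\phi(e)$ be a path in $V_v$ from $\phi(v)$ to $\phi(v')$.

We extend $\phi$ by induction to a chain map from the cellular chains of $Q$ to the singular chains of $\Omega$. If $e$ is a $k$-cell with $2\le k\le n$, then $\phi(\partial e)$ is a $(k-1)$-cycle in $\Omega$ within bounded distance of $e$. By acyclicity it bounds a chain $\phi(e)$ in $\Omega$ that is also within bounded distance of $e$. So every $\phi(e)$ lies in the $R$-neighborhood of $e$, where $R=R(\lambda,d)$ does not depend on $M$.

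These neighborhoods are convex, and they also carry the standard inclusion of cellular chains into singular chains. By the acyclic carrier theorem, $\phi(\partial Q)$ is homologous to $\partial Q$ in the $R$-neighborhood of $\partial Q$. For $M>R$ this neighborhood misses $0$, so $\phi(\partial Q)$ is nonzero in $H_d(\R^n\setminus\{0\})$. But it bounds $\phi(Q)$ in $\Omega\subseteq\R^n\setminus\{0\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
By Lemma \ref{l:acyclic} we may assume that $\Omega$ is $\theta$-thick. Taking $U=\Omega\cap B_0$ shows that $\Hd|_{\partial_+\Omega}$ $\theta$-controls $\Omega$. The cut given by Proposition \ref{p:cut} contains every cube that is not $\eps_0$-flat. So $\mu_{\eps_0}(B)\lesssim_\theta\Hd(\partial_+\Omega\cap100B)$ for every boundary ball. Now apply Theorem \ref{t:A}(i), and enlarge $A$ by a factor $100$.
\end{proof}

\subsection{Reifenberg flat, uniformly rectifiable and lower content regular sets}\label{s:C}
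For sets $E,X$ and a ball $B$, put
\[
d_B(E,X)=r_B^{-1}\max\Big\{\sup_{E\cap B}\dist(\cdot,X),\ \sup_{X\cap B}\dist(\cdot,E)\Big\}.
\]
Let $b\beta_E(B)$ be the infimum of $d_B(E,P)$ over hyperplanes $P$. The set $E$ is \emph{Reifenberg flat} with constant $\eps'$ if $b\beta_E(B)\le\eps'$ for all balls centered on $E$. It is \emph{$(c,d)$-lower content regular} if $\Hd_\infty(E\cap B)\ge cr_B^d$ for all such balls with $r_B<\diam E$.

For a compact lower content regular set, let $\sD$ be a system of Christ--David cubes as in \cite{AV21}, with top cube $E$, and let $B_Q\supseteq Q$ be the ball of radius $\ell(Q)$ about the center of $Q$. Define
\[
\beta_E(B)^2=\inf_P\,r_B^{-d}\int_0^1\Hd_\infty\big(\{x\in E\cap B:\dist(x,P)>tr_B\}\big)\,t\,dt
\]
and
\begin{equation}\label{e:beta}
\beta(E)=(\diam E)^d+\sum_{Q\in\sD}\beta_E(3B_Q)^2\ell(Q)^d.
\end{equation}
Let $\mathrm{BWGL}(C_0,\eps')$ be the set of $Q$ with $b\beta_E(C_0B_Q)\ge\eps'$. Let $\mathrm{BAUP}(C_0,\eps')$ be the set of $Q$ with $d_{C_0B_Q}(E,X)\ge\eps'$ for every union $X$ of hyperplanes. By theorems of Azzam and Schul \cite{AS18} and Azzam and Villa, stated as \cite[Theorems 1.3 and 1.4]{AV21}, for $C_0>1$ and all sufficiently small $\eps'$,
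\begin{equation}\label{e:TST}
\beta(E)\simeq\Hd(E)+\sum_{Q\in\mathrm{BWGL}(C_0,\eps')}\ell(Q)^d\simeq\Hd(E)+\sum_{Q\in\mathrm{BAUP}(C_0,\eps')}\ell(Q)^d,
\end{equation}
with constants depending on $c,d,C_0,\eps'$.

\begin{proof}[Proof of Theorem \ref{t:C}]
Let $B\supseteq B_W$ be a ball and $P$ a hyperplane with $r_B\,d_B(\partial\Omega,P)\le\eps_0\ell(W)$. Then $|\delta-\dist(\cdot,P)|\le\eps_0\ell(W)$ on $3W$. So $3W$ misses $P$, and $W$ is $\eps_0$-flat. Thus
\begin{equation}\label{e:bbeta}
b\beta_{\partial\Omega}(B)\ge\eps_0\ell(W)/r_B\qquad\text{if $W$ is not $\eps_0$-flat and $B\supseteq B_W$}.
\end{equation}
Under the hypothesis of (i), every cube is therefore flat, and Theorem \ref{t:A} applies.

In (ii), \eqref{e:bbeta} assigns to each non-flat $W$ with $\ell(W)\le\diam\partial\Omega$ a nearby cube of $\mathrm{BWGL}(C_0,\eps')$ of comparable size, for suitable $C_0$ and $\eps'$. The assignment is boundedly many-to-one. These cubes satisfy a Carleson packing condition by \cite[Theorem I.2.4]{DS93}. There are boundedly many Whitney cubes of each larger size. Hence $\mu_{\eps_0}(B)\lesssim r_B^d$, and Theorem \ref{t:A} gives (ii) for boundary balls. Any other ball that meets $\Omega$ either lies in a boundary ball of comparable radius or is covered by the last assertion of Proposition \ref{p:carve}.

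In (iii), $\partial_+\Omega=E\cup\partial B(x_0,3\diam E)$ because $|E|=0$. For any fixed $c'>0$, boundedly many Whitney cubes have $\ell(W)\ge c'\diam E$. When $c'(d)$ is small, the smaller cubes near the outer sphere are $\eps_0$-flat, and the smaller non-flat cubes near $E$ are charged to $\mathrm{BWGL}(C_0,\eps')$ as in (ii). By \eqref{e:TST} and Theorem \ref{t:A}, $\cL(\Omega)\lesssim\beta(E)$.

For the converse, fix $\eps'$ so that \eqref{e:TST} holds with $C_0=2$. We claim that there is $k=k(\eps',d)$ such that, for every $Q\in\mathrm{BAUP}(2,\eps')$, some Whitney cube $W$ of $\R^n\setminus E$ meets $kB_Q$, has $\ell(W)\ge\ell(Q)/k$, and is not $\frac1k$-flat.

If not, take counterexamples $E_k$, normalized so that $B_Q=B(0,1)$. Along a subsequence, $\dist(\cdot,E_k)\to\dist(\cdot,X)$ locally uniformly, for some closed set $X\ni0$. The limit is locally affine with unit gradient on $X^c$. On a component $V$ of $X^c$ it equals a single affine function $a$, which vanishes on $\partial V$, and so $V=\{a>0\}$. Disjoint open half-spaces have parallel boundaries, so $X$ is a union of parallel hyperplanes. Since $d_{B(0,2)}(E_k,X)\to0$, this is a contradiction.

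If $\ell(Q)$ is small compared with $k^{-1}\diam E$, the cube $W$ in the claim is a Whitney cube of $\Omega$, and the two distance functions agree on $3W$. Each $W$ serves boundedly many $Q$, and there are boundedly many larger $Q$. So \eqref{e:TST} gives $\beta(E)\lesssim\mu_\eps(\R^n)$ with $\eps=\min(\eps_0,1/k)$. Theorem \ref{t:A} finishes the proof.
\end{proof}

\begin{remark}
In the setting of (i), Lemma \ref{l:spheres} removes no spheres, so $\Omega\cap B(0,1)$ is thick. Theorem \ref{t:B} then decomposes exactly this set, as in the first main theorem of \cite{Kra}.
\end{remark}

\subsection{Examples}\label{s:examples}
\begin{example}[every degree is needed]
For $1\le k\le d$ and small $h>0$, let $\Omega=(0,1)^n\setminus(h\Z^{k+1}\times\R^{d-k})$. Its intersection with any ball is empty or homotopy equivalent to a wedge of $k$-spheres. So the acyclicity condition holds with $\lambda=1$ in every degree except $k$. We have $\Hd(\partial\Omega)\simeq1$. But every $M$-Lipschitz graph domain in $\Omega$ has diameter $\lesssim_Mh$, so any $M$-Lipschitz cover satisfies $1=|\Omega|\lesssim_Mh\sum_i\Hd(\partial D_i)$.
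\end{example}

\begin{example}[contractibility is not enough]
For $d\ge2$, the domain $(0,1)^n\setminus(h\Z^d\times[0,\frac12])$ is contractible and has $\Hd(\partial\Omega)\simeq1$. The same argument, applied to the domains that meet $\{x_n<\frac14\}$, gives $\cL(\Omega)\gtrsim1/h$.
\end{example}

\begin{example}[lower content regularity is not enough]\label{x:cantor}
In Theorem \ref{t:C}(iii), let $E$ be Ahlfors $d$-regular and purely unrectifiable. Then $\Hd(\partial\Omega)<\infty$. By Lemma \ref{l:density}, a Lipschitz cover of finite total area would make $E$ rectifiable, so there is none.
\end{example}

\section{Further questions}

\begin{question}
What is the infimum of the constants that can replace $10$ in Theorem \ref{t:A}?
\end{question}
We have not tried to optimize this number. Our domains accumulate at the codimension two faces of the polytopes in Section \ref{s:carve}, and we do not know whether a dimension-free constant is compatible with local finiteness in $\Omega$.

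\begin{question}
Is there a one-sided beta number whose square sum over Whitney cubes is comparable to $\cL(\Omega)$ for every open set?
\end{question}
Theorem \ref{t:C}(iii) gives a formula of this type, with two-sided beta numbers, for complements of lower content regular sets.

\end{document}
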